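# Deciding Accuracy in Rounded Arithmetic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when a real polynomial can be evaluated with small relative error on a given domain, in the standard model in which every operation commits an arbitrary small relative error and programs may branch. Demmel, Dumitriu and Holtz asked for a procedure that either produces such an algorithm or proves that there is none. Our main result is such a procedure, for every integer polynomial and every semialgebraic domain defined over $\mathbb Q$. It also covers arithmetic enriched with suitable libraries of extra operations. The procedure rests on an exact characterization in terms of leading terms along arcs. On the whole space the answer is explicit: a condition on Newton polytopes decides between relative error $O(\varepsilon)$ and no correct digit at all.

## 1 Introduction

Floating-point error analysis usually rests on one rule: an operation returns its exact result multiplied by $1+\delta$, where $|\delta|\le\varepsilon$ and nothing else is known about $\delta$ [9]. Under this rule, the formula $x_1^2-x_2^2$ may lose all its digits, whereas $(x_1-x_2)(x_1+x_2)$ never does. For $x_1+x_2+x_3$, no rewriting helps, even with branching [5]. The distinction matters in numerical linear algebra, where accurate algorithms for structured matrices depend on evaluating their minors accurately [6].

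Demmel, Dumitriu and Holtz [5] proposed to automate this analysis. Given a polynomial $p$ and a domain $D$, they asked for a procedure that does one of two things:

- **(i) synthesis:** it outputs an algorithm, using $+$, $-$, $\times$ and comparisons, that evaluates $p$ accurately on $D$;
- **(ii) refutation:** it establishes that no such algorithm exists.

They solved the problem for $D=\mathbb C^n$ and left the real case open, even for $D=\mathbb R^n$. The accuracy of a *given* algorithm is decidable by Tarski's theorem. The difficulty is in (ii), which quantifies over algorithms of all sizes.

Two examples show what a solution has to account for. In both, $p=x_1-x_2^2$. First let
$$D_1=\{\,0\le x_2\le 1,\ \ 0<x_3\le \tfrac12,\ \ |x_1-x_2^2-x_3|\le x_3^2\,\}.$$
Direct evaluation has absolute error $O(\varepsilon)$, which is useless for small $x_3$. Now clip its result to the interval $[x_3-x_3^2,\,x_3+x_3^2]$. The relative error becomes $O(\varepsilon+\min(\varepsilon/x_3,x_3))=O(\sqrt\varepsilon)$. So an accurate algorithm may have to combine several formulas, none of which is accurate alone. Next let
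$$D_2=\{\,(x_1-x_2^2)^3=x_3\,\}.$$
Here $p=x_3^{1/3}$ is perfectly conditioned. We will see that nevertheless no accurate algorithm exists.

These are the only two kinds of difficulty. Let $L$ be the finite set of polynomials that one operation can compute from the inputs: essentially $x_i$, $x_i\pm x_j$ and $x_ix_j$. We prove that $p$ can be evaluated accurately on $D$ if and only if, along arcs $x(t)$ in $D$ with $t\to0^+$,

1. the leading terms of the $\ell(x(t))$, for $\ell\in L$, determine the leading term of $p(x(t))$; and
2. the leading coefficient of $p(x(t))$ is an integer polynomial, without constant term, in the leading coefficients of the $\ell(x(t))$.

Necessity is Theorem 11 and sufficiency is Theorem 16. Theorem 18 derives the decision procedure. Theorem 19 gives the explicit answer on $\mathbb R^n$.

The refutation half adapts the key idea of Mazza and Pagani's analysis of automatic differentiation [12]. They call a point *stable* when a single branch-free program traces the execution on a whole neighborhood of it. They show that the other points lie in a countable union of zero sets, which they call a *quasivariety*. We apply this idea to the rounding errors, while the input moves along an arc. For errors outside a quasivariety, leading terms never cancel, and one trace describes the execution on all arcs that agree on the leading terms of $L$. The output of that trace is a polynomial in the errors. Letting the errors tend to zero gives both conditions.

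The synthesis half has two steps. A genericity argument shows that finitely many formulas cover all arcs. The algorithm then has to choose among them using tests that are themselves inexact. We show that a general form of the clipping used for $D_1$ always achieves this.

**Related work.** The model, the problem and its extension to extra "black-box" operations come from [5] and are surveyed in [6]. Those works prove that, for accuracy on $\mathbb R^n$ or $\mathbb C^n$, the zero set of $p$ must be *allowable*: a union of intersections of hyperplanes $x_i=0$ and $x_i=\pm x_j$. For integer polynomials without constant term, this is sufficient over $\mathbb C^n$, but not over $\mathbb R^n$. In the real case they give sufficient conditions and an accurate algorithm for the Motzkin polynomial. They also begin an induction on "dominant terms", which uses Newton polytopes and linear changes of variables and is not completed. Their impossibility proofs already use rounding errors in general position, and Theorem 19 is close in spirit to their analysis of dominant terms. We know of no later solution over the reals.

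We use Pas's quantifier elimination [13] in the way it is used in real tropical geometry [2]; see also [10]. The second condition above resembles the definition of a Khovanskii basis [11]. The link between face polynomials and absence of cancellation is classical [8]. From [12] we borrow the method, but no theorem.

**Contents of the paper.** Sect. 2 defines the model and the two conditions. Sect. 3 and Sect. 4 prove that they are necessary and sufficient. Sect. 5 gives the decision procedure and the explicit criterion. Sect. 6 discusses the scope of the results. Four auxiliary proofs are in Appendix A.

**Notations.** A set is *$\mathbb Q$-semialgebraic* if it is a Boolean combination of polynomial inequalities with integer coefficients. For $Y\subseteq\mathbb R^m$, we write $I(Y)$ for the ideal of polynomials over $\mathbb Q$ vanishing on $Y$. For an ideal $\mathfrak p$, we write $V(\mathfrak p)$ for its real zero set. We let $|\delta|=\max_\nu|\delta_\nu|$. Standard facts of semialgebraic geometry are used as in [3].

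## 2 Rounded Arithmetic

Throughout, $p\in\mathbb Z[x_1,\dots,x_n]$ and $D\subseteq\mathbb R^n$ is $\mathbb Q$-semialgebraic.

### 2.1 Algorithms and Accuracy

A *library* is a finite set of integer polynomials containing $a+b$ and $ab$. The *classical* library contains only these two.

**Definition 1 (algorithm).** An *algorithm* is a finite rooted tree. An *operand* at a node is $0$, an input $\pm x_i$, or a value $\pm c_\mu$ computed at an operation node $\mu$ above it. There are three kinds of nodes.

- An *operation node* $\nu$ applies a polynomial $q$ of the library to operands, and sets $c_\nu=(1+\delta_\nu)\,q(\text{operands})$.
- A *test node* compares two operands exactly, and branches on $<$, $=$ or $>$.
- A *leaf* returns an operand.

We write $A(x,\delta)$ for the output of the algorithm $A$.

Negation is exact, so subtraction is available. Allowing $0$ as an operand changes nothing, since $x_1-x_1$ is computed exactly.

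**Definition 2 (accuracy [5]).** $A$ is *accurate* for $p$ on $D$ if for every $\eta>0$ there is $\varepsilon>0$ such that
$$|A(x,\delta)-p(x)|\le\eta\,|p(x)|\qquad\text{for all }x\in D\text{ and }|\delta|\le\varepsilon .$$

An *instance* of an operation is obtained by substituting, for each argument, one of $0$, $\pm x_i$, $\pm u_j$. Here the $u_j$ are new variables, standing for computed values. Let $L\subseteq\mathbb Z[x]$ be the finite set consisting of the $x_i$ and the nonzero instances that contain no $u_j$.

**Definition 3 (closed library).** A library is *closed* if, in every instance $\sum_\alpha a_\alpha(x)u^\alpha$, each $a_\alpha$ with $\alpha\neq0$ is an integer multiple of a possibly empty product of members of $L$.

The coefficient $a_0$ always lies in $L\cup\{0\}$. The classical library is closed. It stays closed after adding any integer affine forms, such as constants or $a+b+c$. It also stays closed after adding the fused multiply-add $ab+c$ together with $a+1$. From now on the library is closed.

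### 2.2 Leading Terms

Let $K$ be the field of real Puiseux series in $t$, ordered so that $t$ is a positive infinitesimal. It is real closed, so first-order statements about $\mathbb R$ *transfer* to $K$ and back. In particular $D(K)$ and $A(x,\delta)$ make sense over $K$. The points of $D(K)$ are the arcs of the Introduction.

For $a\ne0$, let $\operatorname{lt}a=(\operatorname{lc}a)\,t^{\operatorname{ord}a}$ be its term of least order. Put $\operatorname{lt}0=\operatorname{lc}0=0$ and $\operatorname{ord}0=\infty$. We write $a\sim b$ if $\operatorname{lt}a=\operatorname{lt}b$. We call $a$ *infinitesimal* if $\operatorname{ord}a>0$, and write $o(1)$ for any such element. If $\operatorname{ord}a\ge0$, then $\operatorname{st}a$ denotes the constant term of $a$. These notations apply to vectors coordinatewise.

**Lemma 4 (transfer).** *Let $d\ge0$ be a semialgebraic function on $D$. Suppose that $A(x,\delta)\sim p(x)$ whenever $x\in D(K)$ and both $d(x)$ and $\delta$ are infinitesimal. Then there are an integer $k\geq1$ and a rational $\varepsilon_0\in(0,1]$ such that, for every real $0<\varepsilon\le\varepsilon_0$, over both $\mathbb R$ and $K$,*
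$$x\in D,\quad d(x)\le\varepsilon,\quad|\delta|\le\varepsilon\quad\Longrightarrow\quad|A(x,\delta)-p(x)|^k\le\varepsilon\,|A(x,\delta)|^k .$$
*In particular, if $d=0$, then $A$ is accurate, with relative error $O(\varepsilon^{1/k})$.*

For $x\in K^n$, let $R_x\subseteq\mathbb R$ be the set of values of integer polynomials without constant term at the numbers $\operatorname{lc}\ell(x)$, $\ell\in L$. It is a ring, possibly without unit. Write $x\approx x'$ if $\ell(x)\sim\ell(x')$ for all $\ell\in L$.

**Definition 5 (the two conditions).**

- **(C1)** For all $x,x'\in D(K)$, if $x\approx x'$ then $p(x)\sim p(x')$.
- **(C2)** For all $x\in D(K)$, we have $\operatorname{lc}p(x)\in R_x$.

The example $D_2$ satisfies (C1). It violates (C2) at $x=(9+2^{1/3}t,\ 3,\ 2t^3)$, where $R_x\subseteq\mathbb Z$ and $\operatorname{lc}p(x)=2^{1/3}$.

### 2.3 Definable Sets and Generic Points

A subset of $K^m$ is *definable* if it is given by a first-order formula without parameters, built from $+$, $\times$, $<$ and comparisons of orders. The relation $\sim$ is definable. We need the following known result.

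**Proposition 6 (Pas [13]; see also [2]).** *If $G\subseteq(K\setminus\{0\})^m$ is definable, then $\{(\operatorname{lc}z,\operatorname{ord}z):z\in G\}$ is a finite union of products $Y\times W$. Here $Y\subseteq\mathbb R^m$ is $\mathbb Q$-semialgebraic, and $W\subseteq\mathbb Q^m$ is a Boolean combination of homogeneous linear inequalities with integer coefficients. Such a description can be computed from a formula for $G$.*

This is Pas's elimination of field quantifiers for Henselian fields of residue characteristic zero with an angular component, here $\operatorname{lc}$. It is followed by quantifier elimination in $\mathbb R$ and in the ordered group $\mathbb Q$. It is effective because the theories involved are recursively axiomatized.

A finite set $\mathcal B\subseteq\mathbb Z^m$ partitions $\mathbb Q^m$ into *cones*, according to the signs of the numbers $\beta\cdot w$, for $\beta\in\mathcal B$. The real span of a cone $\sigma$ is the orthogonal complement of those $\beta\in\mathcal B$ that vanish on $\sigma$.

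**Lemma 7 (fibers).** *Let $G\subseteq(K\setminus\{0\})^m$ be definable. For every sufficiently large finite $\mathcal B$, the set $\{\operatorname{lc}z:z\in G,\ \operatorname{ord}z=w\}$ depends only on the cone $\sigma$ containing $w$. This set, denoted $Y_\sigma$, is $\mathbb Q$-semialgebraic. It is invariant under $y\mapsto(y_je^{v_j})_j$ for every $v$ in the real span of $\sigma$.*

**Lemma 8 (generic points).** *Let $Y\subseteq\mathbb R^m$ be $\mathbb Q$-semialgebraic, and let $\mathfrak p\subseteq\mathbb Q[y]$ be a prime ideal. Then $Y$ contains a point $y$ with $I(y)=\mathfrak p$ if and only if $Y\cap V(\mathfrak p)$ is nonempty and has the same dimension as $\mathbb Q[y]/\mathfrak p$. This is the case for every minimal prime over $I(Y)$.*

## 3 Necessity of the Conditions

### 3.1 Traces

Fix an algorithm $A$ and a point $x\in K^n$. In this section the input is an arc, but the rounding errors are real numbers.

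**Definition 9 (stable errors).** A real vector $\delta$ is *stable* for $x$ if its coordinates are algebraically independent over the field $\Bbbk_x=\mathbb Q(\operatorname{lc}\ell(x):\ell\in L)$.

Since $\Bbbk_x$ is countable, the unstable vectors form a countable union of zero sets of nonzero polynomials. Hence there are stable vectors arbitrarily close to $0$.

**Lemma 10 (trace).** *To each leaf of $A$ one can attach a polynomial $F$ in the errors, with coefficients in $R_x$, and a rational $w$, with the following property. If $\delta$ is stable for $x$ and $x'\approx x$, then the runs on $(x,\delta)$ and $(x',\delta)$ reach the same leaf, and for that leaf*
$$\operatorname{lt}A(x,\delta)=\operatorname{lt}A(x',\delta)=F(\delta)\,t^{w}.$$

*Proof.* Going down the tree, we attach a pair $(F_\nu,w_\nu)$ to every operation node. The pair does not depend on the values of the errors. We maintain two invariants.

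- **(a)** $F_\nu$ has coefficients in $R_x$. It is either zero, or $1+\delta_\nu$ times a nonzero polynomial in the errors of nodes above $\nu$.
- **(b)** If $\delta$ is stable and the runs reach $\nu$, then $\operatorname{lt}c_\nu=F_\nu(\delta)t^{w_\nu}$ in both runs.

By (a), each nonzero $F_\mu$ on a path involves a variable absent from the earlier ones. So the nonzero $F_\mu$ on a path are algebraically independent over $\Bbbk_x$.

Consider an operation node $\nu$. Replace each operand $\pm c_\mu$ by $0$ if $F_\mu=0$, and by $\pm u_\mu$ otherwise. This gives an instance $\sum_\alpha a_\alpha u^\alpha$. As the library is closed, $a_\alpha(x)\sim a_\alpha(x')$ for every $\alpha$. Moreover $\operatorname{lc}a_0(x)\in R_x$, and $\operatorname{lc}a_\alpha(x)\in R_x\cup\mathbb Z$ for $\alpha\ne0$.

If all the $a_\alpha(x)$ vanish, set $F_\nu=0$ and $w_\nu=0$. Otherwise, let $w_\nu$ be the minimum of $\operatorname{ord}a_\alpha(x)+\sum_\mu\alpha_\mu w_\mu$. Summing over the $\alpha$ that attain it, put
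$$H=\sum_\alpha\operatorname{lc}a_\alpha(x)\prod_\mu F_\mu^{\alpha_\mu}.$$
The coefficients of $H$ lie in $R_x$. By algebraic independence, $H$ is a nonzero polynomial, so $H(\delta)\neq0$ for stable $\delta$. Therefore, in both runs, the exact result of the operation has leading term $H(\delta)t^{w_\nu}$. Set $F_\nu=(1+\delta_\nu)H$.

A test reads the sign of a difference of two operands. This difference is the exact value of an instance of $a+b$. By the computation just made, it has the same leading term in both runs, so they take the same branch.

Finally, a leaf returns $0$, $\pm x_i$ or $\pm c_\nu$, and each of these has a leading term of the required form. ∎

### 3.2 What an Accurate Algorithm Can Compute

**Theorem 11 (necessity).** *If $p$ has an accurate algorithm on $D$, then (C1) and (C2) hold.*

*Proof.* Let $A$ be accurate, and let $x\approx x'$ be points of $D(K)$. For each pair $(\eta,\varepsilon)$, the inequality of Definition 2 transfers to $K$. When $\eta<1$, it implies that $A(x,\delta)$ and $p(x)$ have the same order, and that
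$$|\operatorname{lc}A(x,\delta)-\operatorname{lc}p(x)|\le\eta\,|\operatorname{lc}p(x)|.$$
The same holds at $x'$.

Choose stable vectors $\delta^{(i)}\to0$. The tree is finite, so we may assume that they all lead to the same leaf. Let $F$ be its polynomial. By Lemma 10, $p(x)$ and $p(x')$ have the same order, and
$$\operatorname{lc}p(x)=\lim_iF(\delta^{(i)})=\operatorname{lc}p(x').$$
This proves (C1). The limit equals $F(0)\in R_x$, which proves (C2). ∎

## 4 Sufficiency of the Conditions

We now assume (C1) and (C2). By Lemma 4, it is enough to build an algorithm such that $A(x,\delta)\sim p(x)$ for all $x\in D(K)$ and all infinitesimal $\delta$. In this section, all errors are infinitesimal.

The algorithm first computes each $\ell\in L$, with at most one operation, and tests its sign. These tests are always answered correctly. We may therefore fix the signs and restrict to the corresponding part $D'$ of $D$.

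Let $z(x)\in K_{>0}^m$ list the nonzero values $|\ell(x)|$ for $x\in D'(K)$. The algorithm holds a vector $\hat z\sim z(x)$. If $m=0$, then (C2) gives $p(x)=0$ and we return $0$. So assume $m\geq1$. From here on we use only classical operations.

### 4.1 Finitely Many Formulas

An integer polynomial without constant term can be evaluated *term by term*, with its coefficients realized by repeated addition. The effect of rounding is to multiply each summand by $1+o(1)$.

**Definition 12 (fit).** A polynomial $P\in\mathbb Z[z]$ without constant term *fits* $x\in D'(K)$ if $P(z(x))\sim p(x)$ and every monomial of $P$ has order at least $\operatorname{ord}p(x)$ at $z(x)$.

If $P$ fits $x$, then its term-by-term evaluation at $\hat z$ is $\sim p(x)$. Whether $P$ fits $x$ depends only on $\operatorname{lt}z(x)$ and $\operatorname{lt}p(x)$.

**Lemma 13 (finiteness).** *There are $P_1,\dots,P_r$ such that every $x\in D'(K)$ is fitted by some $P_i$.*

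*Proof.* The zero polynomial fits the points where $p(x)=0$. For the others, apply Lemma 7 to
$$G=\{(z(x),p(x)):x\in D'(K),\ p(x)\ne0\}.$$
Fix a cone $\sigma$ with $Y_\sigma\neq\emptyset$, and a minimal prime $\mathfrak p\subseteq\mathbb Q[y_1,\dots,y_{m+1}]$ over $I(Y_\sigma)$. By Lemma 8, there is $y\in Y_\sigma$ with $I(y)=\mathfrak p$. By (C2), the ideal $\mathfrak p$ contains $y_{m+1}-P$ for some $P\in\mathbb Z[y_1,\dots,y_m]$ without constant term.

We claim that $\mathfrak p$ is homogeneous for the grading given by any integer vector $w\in\sigma$. Take $\lambda>0$ transcendental over $\mathbb Q(y)$. The point $y'=(\lambda^{w_j}y_j)_j$ lies in $Y_\sigma$, by Lemma 7. A polynomial vanishes at $y'$ exactly when all its $w$-homogeneous components vanish at $y$. Thus $I(Y_\sigma)\subseteq I(y')\subseteq\mathfrak p$. Since $I(y')$ is prime, minimality gives $I(y')=\mathfrak p$, and the claim follows.

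Apply the claim to finitely many integer vectors of $\sigma$ that span it. We may then discard monomials from $P$, keeping $y_{m+1}-P\in\mathfrak p$, until every remaining monomial has $w$-degree $w_{m+1}$ for all $w\in\sigma$.

Now suppose that $(z(x),p(x))$ has its vector of orders in $\sigma$ and its vector of leading coefficients in $V(\mathfrak p)$. Every monomial of $P$ then has order $\operatorname{ord}p(x)$ at $z(x)$. The coefficient of $t^{\operatorname{ord}p(x)}$ in $P(z(x))$ is $P(\operatorname{lc}z(x))=\operatorname{lc}p(x)$. Hence $P$ fits $x$.

There are finitely many pairs $(\sigma,\mathfrak p)$, and they account for every point of $G$. ∎

### 4.2 Choosing a Formula

We first describe the regions of validity of the $P_i$ in bounded coordinates. For a finite nonempty $\mathcal B\subseteq\mathbb Z^m$ and $z\in K^m_{>0}$, set
$$h(z)=\Big(\frac{z^\beta}{1+z^\beta}\Big)_{\beta\in\mathcal B},\qquad e(z)=\operatorname{st}h(z)\in[0,1]^{\mathcal B}.$$
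We abbreviate $e(z(x))$ to $e(x)$.

**Lemma 14 (bounded coordinates).** *For a suitable $\mathcal B$, there are $\mathbb Q$-semialgebraic sets $E_1,\dots,E_r\subseteq[0,1]^{\mathcal B}$ such that, for $x\in D'(K)$, the polynomial $P_i$ fits $x$ if and only if $e(x)\in E_i$.*

*Proof.* Let $G_i$ be the set of $z$ such that $z\sim z(x)$ for some $x\in D'(K)$ fitted by $P_i$. This set is definable, and membership in it depends only on $\operatorname{lt}z$. By (C1), $P_i$ fits $x$ if and only if $z(x)\in G_i$.

Choose $\mathcal B$ large enough for Lemma 7 to apply to every $G_i$. Write $w=\operatorname{ord}z$ and $y=\operatorname{lc}z$. The $\beta$-coordinate of $e(z)$ is
$$0\ \text{ if }\beta\cdot w>0,\qquad 1\ \text{ if }\beta\cdot w<0,\qquad \frac{y^\beta}{1+y^\beta}\in(0,1)\ \text{ if }\beta\cdot w=0 .$$
So $e(z)$ determines the cone $\sigma$ of $w$. It also determines $y^\beta$ for each $\beta\in\mathcal B$ vanishing on $\sigma$, and hence $\log y$ modulo the span of $\sigma$. By the invariance in Lemma 7, it determines whether $z\in G_i$.

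Put $E_i=e(G_i)$. The displayed formula exhibits $E_i$ as a finite union of images of the sets $Y_\sigma$ under rational maps. It is therefore $\mathbb Q$-semialgebraic. ∎

The algorithm cannot simply test whether $e(x)\in E_i$, because $h$ is known only up to infinitesimals. The next lemma gets around this. Say that an algorithm is *correct over* $Z\subseteq[0,1]^{\mathcal B}$ if its output is $\sim p(x)$ for all $x\in D'(K)$ with $e(x)\in Z$ and all infinitesimal errors.

**Lemma 15 (gluing).** *Let $Z$ be closed and $\mathbb Q$-semialgebraic. If $A$ is correct over $Z$ and $B$ is correct over $U$, then some algorithm is correct over $Z\cup U$.*

*Proof.* We may assume $Z\ne\emptyset$. The finiteness theorem [4, 14] says that a closed $\mathbb Q$-semialgebraic set is a finite union of finite intersections of sets $\{g\ge0\}$, with $g$ an integer polynomial. Write $Z=\bigcup_i\bigcap_j\{g_{ij}\ge0\}$ in this way, and put
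$$d(x)=\min_i\max_j\max\{0,\,-g_{ij}(h(z(x)))\}.$$
Then $d(x)$ is infinitesimal exactly when $e(x)\in Z$. Lemma 4, applied to $A$ and $d$ on $D'$, provides $k$ and $\varepsilon_0$.

*Computing $d$ without division.* Write $\beta=\beta^+-\beta^-$ with $\beta^\pm\geq0$, and put $m_\beta^\pm=z_1z^{\beta^\pm}$. The $\beta$-coordinate of $h$ is $m_\beta^+/(m_\beta^++m_\beta^-)$. Let $s\ge1$ bound the degrees of the $g_{ij}$, and set
$$M=\prod_\beta(m_\beta^++m_\beta^-)^s.$$
Each $M\,g_{ij}(h)$ is an integer combination of nonconstant monomials in $z$, all bounded by $M$. Its term-by-term evaluation therefore gives $M\,(g_{ij}(h)+o(1))$. Maxima and minima are taken by exact comparisons. In this way we compute
$$\hat M\sim M\qquad\text{and}\qquad\hat d=M\,(d(x)+o(1)).$$

*The algorithm.* Run $A$ and $B$, obtaining $a$ and $b$. Return $b$ if one of the tests
$$\text{(T1)}\quad 2\hat d\ge\varepsilon_0\hat M,\qquad\qquad\text{(T2)}\quad\hat M\,|b-a|^k\le2\hat d\,|a|^k$$
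succeeds, and return $a$ otherwise. Clear the denominator of $\varepsilon_0$ in (T1). Each side of each test is then computed from the stored values $a,b,\hat d,\hat M$ with infinitesimal relative error.

*Case $e(x)\in Z$.* Here $a\sim p(x)$ and $\hat d/\hat M$ is infinitesimal. So (T1) fails. If (T2) succeeds, then $b\sim a$. Either output is correct.

*Case $e(x)\in U\setminus Z$.* Here $b\sim p(x)$ and $d_0=\operatorname{st}d(x)>0$. If $d_0>\varepsilon_0/2$, then (T1) succeeds. Otherwise apply Lemma 4 with $\varepsilon=\frac32d_0\le\varepsilon_0$, to obtain
$$|a-p(x)|^k\le\tfrac32d_0\,|a|^k.$$
If $a=0$, then $p(x)=b=0$ and either output is correct. If $a\ne0$, then $|p(x)|\le2|a|$, so $b-p(x)=o(1)\,a$. Hence
$$|b-a|^k\le\big(\tfrac32d_0+o(1)\big)|a|^k.$$
Since $2\hat d/\hat M=2d_0+o(1)$, the test (T2) succeeds. ∎

**Theorem 16 (characterization).** *Over a closed library, $p$ has an accurate algorithm on $D$ if and only if (C1) and (C2) hold.*

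*Proof.* Necessity is Theorem 11. For sufficiency, call *atoms* the cells of the partition of the cube $[0,1]^{\mathcal B}$ generated by the $E_i$. There is a chain of closed $\mathbb Q$-semialgebraic sets
$$\emptyset=Z_0\subseteq Z_1\subseteq\dots\subseteq Z_N=[0,1]^{\mathcal B}$$
such that each $Z_j\setminus Z_{j-1}$ lies in one atom.

To obtain it, start from the cube. Given a nonempty closed set $Z$, remove one at a time the interiors, relative to $Z$, of its intersections with the atoms. Each intermediate set is closed. The last one has smaller dimension than $Z$, because the frontier of a semialgebraic set has smaller dimension than the set. Repeat until nothing is left.

Over each atom we have a correct algorithm. If the atom lies in $E_i$, evaluate $P_i$ term by term. If it lies in no $E_i$, then it contains no point $e(x)$, by Lemmas 13 and 14, and any algorithm will do.

By Lemma 15 and induction on $j$, some algorithm is correct over $Z_N$, that is, on all of $D'(K)$. Assemble these algorithms over the sign patterns of $L$, and apply Lemma 4 with $d=0$. ∎

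## 5 Decidability of Accuracy

### 5.1 Arbitrary Domains

**Lemma 17 (membership).** *Given generators of a prime ideal $\mathfrak p\subseteq\mathbb Q[y_1,\dots,y_{m+1}]$, one can decide whether $\mathfrak p$ contains $y_{m+1}-P$ for some $P\in\mathbb Z[y_1,\dots,y_m]$ without constant term.*

**Theorem 18 (decision procedure).** *There is a procedure which, given a closed library, $p\in\mathbb Z[x]$ and a $\mathbb Q$-semialgebraic set $D$, either outputs an algorithm that is accurate for $p$ on $D$, or correctly reports that none exists.*

*Proof.* By transfer, (C1) is equivalent to the following sentence over $\mathbb R$, which is decidable:
$$\forall\eta>0\ \exists\varepsilon>0\ \forall x,x'\in D:\quad\bigwedge_{\ell\in L}|\ell(x')-\ell(x)|\le\varepsilon|\ell(x)|\ \Longrightarrow\ |p(x')-p(x)|\le\eta|p(x)|.$$
If it is false, report that no algorithm exists.

Otherwise, compute the $\mathbb Q$-semialgebraic set
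$$Y=\{((\operatorname{lc}\ell(x))_{\ell\in L},\ \operatorname{lc}p(x)):x\in D(K)\},$$
by applying Proposition 6 to each pattern of vanishing coordinates. Condition (C2) fails exactly when there is a prime ideal $\mathfrak p$ such that

- $\mathfrak p=I(y)$ for some $y\in Y$; and
- $\mathfrak p$ fails the test of Lemma 17.

For an ideal given by generators, primality and dimension are computable [7]. The dimension of a semialgebraic set is computable too. So the first property is decidable by Lemma 8, and the second by Lemma 17.

Now run two searches in parallel. One enumerates algorithms and tests their accuracy, which is a first-order property of $\mathbb R$. The other enumerates ideals and tests the two properties above. By Theorem 16, exactly one search succeeds. ∎

### 5.2 The Whole Space

For the classical library on $\mathbb R^n$, the criterion becomes explicit. A *chamber* $C$ is specified by a permutation $\pi$ and signs $s_i=\pm1$. It is the set of points
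$$x_{\pi(i)}=s_i(\xi_1+\dots+\xi_i),\qquad\xi\in\mathbb R_{\ge0}^n .$$
Let $p_C(\xi)$ be $p$ written in these coordinates. For a nonempty face $F$ of the Newton polytope of $p_C$, possibly the whole polytope, the *face polynomial* $p_{C,F}$ is the sum of the terms of $p_C$ with exponent in $F$.

**Theorem 19 (dichotomy).** *Take the classical library. Let $D$ be a union of chambers, for instance $\mathbb R^n$ or $\mathbb R^n_{\geq0}$, and let $p(0)=0$.*

1. *Suppose that, for every chamber $C\subseteq D$, no face polynomial of $p_C$ has a zero in $\mathbb R^n_{>0}$. Then the following algorithm has relative error $O(\varepsilon)$ on $D$: find by comparisons a chamber $C\subseteq D$ containing $x$, compute $\xi$, and evaluate $p_C$ term by term.*
2. *Otherwise, for all $\varepsilon>0$ and $\eta<1$, no algorithm achieves relative error at most $\eta$ for all $x\in D$ and $|\delta|\le\varepsilon$.*

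The assumption $p(0)=0$ is necessary for accuracy, since every classical algorithm returns $0$ on input $0$.

*Proof.* (1) Let $S(\xi)$ be the sum of the absolute values of the terms of $p_C$. Each $\xi_i$ is computed with at most one rounding, so the absolute error is $O(\varepsilon)S(\xi)$. It remains to show that $|p_C|\ge cS$ on $\mathbb R^n_{\ge0}$ for some real $c>0$.

If not, transfer gives $\xi\in K^n_{\ge0}$ with $|p_C(\xi)|<tS(\xi)$. The terms that do not vanish at $\xi$ form a face of the Newton polytope, and those of least order among them form a face $F$. The inequality says that their leading terms cancel. So $p_{C,F}$ vanishes at $\operatorname{lc}\xi$. It does not involve the coordinates where $\xi$ vanishes, so it has a zero in $\mathbb R^n_{>0}$, a contradiction.

(2) Let $p_{C,F}(y)=0$ with $y\in\mathbb R^n_{>0}$. Choose $w\in\mathbb Q^n$ whose minimum on the Newton polytope is attained exactly on $F$. Let $\mu$ be this minimum, and choose $g>0$ such that all exponents of $p_C$ outside $F$ have $w$-weight at least $\mu+g$.

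Choose $v\in\mathbb R^n$ such that $\tau\mapsto p_{C,F}(y+\tau v)$ is not identically zero. It vanishes at $0$ to some order $j\ge1$. Take a rational $\gamma$ with $0<\gamma<g/j$, and let $x,x'\in D(K)$ be the points of $C$ with coordinates
$$\xi_i=y_it^{w_i},\qquad\xi_i'=(y_i+v_it^\gamma)\,t^{w_i}.$$
Up to sign, every member of $L$ is a polynomial in $\xi$ with nonnegative coefficients. Hence $x\approx x'$. On the other hand,
$$\operatorname{ord}p(x')=\mu+j\gamma<\mu+g\le\operatorname{ord}p(x).$$

Suppose that an algorithm achieves relative error $\eta<1$. By transfer, its output has the same order as $p$, both at $x$ and at $x'$. For a stable $\delta$ with $|\delta|\le\varepsilon$, this contradicts Lemma 10. ∎

For example, the zero set of $(x_1-2x_2)^2x_3^2+x_1^4+x_2^4$ is $\{x_1=x_2=0\}$, which is allowable. In the chamber $0\le x_2\le x_1\le x_3$, the terms of highest degree in $\xi_3$ form the face polynomial $(\xi_2-\xi_1)^2\xi_3^2$. So no algorithm can guarantee a correct digit.

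## 6 Discussion and Perspectives

**Conditioning and computability.** Condition (C1) says that $p$ is well conditioned with respect to the quantities in $L$. On $\mathbb R^n$, with the classical library and $p(0)=0$, the proof of Theorem 19 shows that this is the only obstruction. The example $D_2$ shows that general domains add a second, algebraic one. This is why the procedure involves Gröbner bases over $\mathbb Z$ as well as real quantifier elimination.

**The scope of the model.** We have followed [5] in taking algorithms to be finite and division-free, with independent rounding errors. The impossibility results concern this model. They do not apply to algorithms that exploit the bit structure of floating-point numbers. We have not treated division or unbounded loops.

**Libraries that are not closed.** Closedness is needed so that an operation mixing exact inputs with computed values reveals nothing beyond $L$. Without it, a coefficient of an instance may become visible only when the computed arguments have suitable magnitudes. Theorem 18 does not cover such libraries, and we leave their decidability open.

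**Efficiency.** We give no complexity bound for the procedure of Theorem 18, and the algorithms it produces may be large. Even in Theorem 19, the expansion of $p_C$ may be much longer than a given formula for $p$. Characterizing the families of polynomials that admit accurate algorithms of polynomial cost is a separate problem.

## A Proofs of Sections 2 and 5

*Proof of Lemma 4.* For real $\varepsilon>0$, let $\rho(\varepsilon)$ be the least $\eta\in[0,1]$ such that $|A-p|\le\eta|A|$ for all real $x\in D$ and $\delta$ with $d(x)\le\varepsilon$ and $|\delta|\le\varepsilon$. Put $\rho(\varepsilon)=1$ if there is no such $\eta$. The function $\rho$ is semialgebraic and nondecreasing.

Suppose that $\rho$ does not tend to $0$ at $0$. Then for some real $\eta>0$ and every $\varepsilon>0$, there are such $x$ and $\delta$ with $|A-p|>\eta|A|$. Transfer this statement to $K$ and take $\varepsilon=t$. This contradicts the hypothesis.

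A semialgebraic function tending to $0$ at $0$ is at most $\varepsilon^{1/k}$ near $0$, for some $k$. This gives the inequality over $\mathbb R$, and it transfers to $K$. The last assertion follows because $|A-p|\le\eta|A|$ with $\eta<1$ implies $|A-p|\le\frac{\eta}{1-\eta}|p|$. ∎

*Proof of Lemma 7.* Let $\mathcal B$ contain all the linear forms appearing in Proposition 6. The fiber over $w$ then depends only on the cone of $w$, and it is $\mathbb Q$-semialgebraic.

For real $\lambda>0$, the substitution $t\mapsto\lambda t$ is an automorphism of $K$ preserving $<$ and $\operatorname{ord}$. It therefore preserves $G$. On elements with $\operatorname{ord}z=w$, it multiplies $\operatorname{lc}z_j$ by $\lambda^{w_j}$. This gives the invariance for $v=(\log\lambda)w$ with $w\in\sigma$. Sums of such vectors fill the real span of $\sigma$. ∎

*Proof of Lemma 8.* For a nonempty $\mathbb Q$-semialgebraic set $X$, three numbers coincide: $\dim X$, the largest transcendence degree of $\mathbb Q(y)$ for $y\in X$, and the Krull dimension of $\mathbb Q[y]/I(X)$.

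Indeed, some projection of $X$ on $\dim X$ coordinates has nonempty interior, and so contains a point with algebraically independent coordinates. Thus the first number is at most the second. The second is clearly at most the third. Finally, every projection on $\dim X+1$ coordinates has empty interior, and so lies in the zero set of a nonzero rational polynomial. Thus the third is at most the first.

A point $y\in V(\mathfrak p)$ satisfies $I(y)=\mathfrak p$ exactly when its transcendence degree equals $\dim\mathbb Q[y]/\mathfrak p$. Taking $X=Y\cap V(\mathfrak p)$ proves the equivalence.

Now let $\mathfrak p$ be minimal over $I(Y)$. Choose $g\notin\mathfrak p$ lying in all the other minimal primes. If $f$ vanishes on $X$, then $fg$ vanishes on $Y$, so $f\in\mathfrak p$. Hence $I(X)=\mathfrak p$, and $X$ is nonempty and has the required dimension. ∎

*Proof of Lemma 17.* Compute $J=\mathfrak p\cap\mathbb Z[y]$ [7]. Then compute a strong Gröbner basis of $J$ for a lexicographic order in which $y_{m+1}$ is largest [1, Ch. 4]. "Strong" means that the leading term of each nonzero element of $J$ is divisible by the leading term of some basis element.

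Since $J\cap\mathbb Z=0$, the ideal $J$ contains some $y_{m+1}-P_0$ with $P_0\in\mathbb Z[y_1,\dots,y_m]$ exactly when a basis element has leading term $\pm y_{m+1}$. In that case, this element provides $P_0$.

All other solutions differ from $P_0$ by an element of $J\cap\mathbb Z[y_1,\dots,y_m]$. This ideal is generated by the basis elements free of $y_{m+1}$. So a solution without constant term exists exactly when $P_0(0)$ lies in the ideal of $\mathbb Z$ generated by the constant terms of those elements. ∎
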